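\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fs}{\mathbf{s}}
\newcommand{\ft}{\mathbf{t}}
\newcommand{\dG}{d_{\rm GHP}}
\newcommand{\oH}{\overline{H}}
\newcommand{\eps}{\varepsilon}

\title[Functional convergence to the Aldous diffusion]{Continuum tree evolutions from arbitrary initial states\\ and functional convergence to the Aldous diffusion}
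\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Aldous chain on binary trees with $n$ leaves, with edges of length $n^{-1/2}$ and $n^2$ steps per unit time, converges as a process in the Gromov--Hausdorff--Prokhorov space. This was previously known for finite-dimensional distributions in stationarity. We allow arbitrary initial trees and give necessary and sufficient conditions for convergence, both away from time zero and including it. The results hold for the down-up chains of the alpha-gamma model with any $0<\gamma\le\alpha<1$, and so also yield continuous stationary evolutions of the stable trees. The limit is a function of a Feller diffusion of sampled tree shapes, which links the metric and the algebraic versions of the Aldous diffusion. Its paths are locally $\theta$-H\"older if and only if $\theta<\gamma/2$.
\end{abstract}

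\maketitle

\section{Introduction}

\noindent Take a binary tree with $n$ leaves, remove a uniformly chosen leaf, and graft it back onto a uniformly chosen edge. Repeating this move gives the Aldous chain \cite{Aldous00}. Its equilibrium, with distances divided by $\sqrt n$, converges to a Brownian continuum random tree (CRT) \cite{AldousCRT1}. Aldous \cite{AldousOP} conjectured that the whole chain, sped up by $n^2$, converges to a diffusion on continuum trees.

Forman, Pal, Rizzolo and Winkel \cite[Theorems 4 and 5]{FPRW18} constructed the first stationary Markovian projection of such a process. Their 2-tree evolution follows the masses and distances along one spine. They went on to $k$ sampled leaves in \cite{FPRWk} and to the whole tree in the memoir \cite{FPRW23}. The process of \cite{FPRW23}, called the \emph{Aldous diffusion}, is stationary, Markovian, and continuous in the Gromov--Hausdorff--Prokhorov (GHP) metric. It is the limit of the stationary rooted chain, run by a Poisson clock, in the sense of finite-dimensional distributions. It is not strongly Markovian. L\"ohr, Mytnik and Winter \cite{LMW} instead discarded the metric and kept only the shapes of sampled subtrees. In that topology they proved functional convergence of the unrooted chain to a Feller diffusion.

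These works leave open functional convergence in the GHP metric, the behaviour of distances out of equilibrium, and the relation between the two limits, on which there is a conjecture in \cite[Section 1.1]{FPRWk}. Metric limits for multifurcating trees were conjectured by S\o rensen \cite{Sorensen} and proposed by Shi and Winkel \cite{ShiWinkel}, who proved scaling limits for the masses along a spine. We address these questions together, in the alpha-gamma model of Chen, Ford and Winkel \cite{CFW}.

Fix $0<\gamma\le\alpha<1$. Let $\bT_n$ be the set of unlabelled, unordered rooted trees with $n$ leaves in which the root $\rho$ has one child, and every other vertex is a leaf or a \emph{branch point} with at least two children. The root does not count as a leaf. If $\gamma=\alpha$, we only admit branch points with two children.

\begin{definition}\label{def:chain}
A \emph{down-move} deletes a uniform leaf and suppresses its parent if only one child remains. For an \emph{up-move}, give weight $1-\alpha$ to each edge ending in a leaf, weight $\gamma$ to each other edge, and weight $(c-1)\alpha-\gamma$ to each branch point with $c$ children. On a tree in $\bT_n$ these weights sum to $n-\alpha$. Choose one of these \emph{sites} with probability proportional to its weight and attach a new leaf there, subdividing the site if it is an edge. The \emph{down-up chain} $(T_n(j),\,j\ge0)$ on $\bT_n$ makes a down-move and then an up-move at each step.
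\end{definition}

The rooted Aldous chain is the case $\alpha=\gamma=\frac12$. Let $(\bM,\dG)$ be the complete separable space of isometry classes of compact rooted metric spaces with a probability measure \cite{ADH}. For $\ft\in\bT_n$, let $\sigma(\ft)\in\bM$ be the vertex set of $\ft$ with $n^{-\gamma}$ times the graph distance and the uniform distribution on the leaves. We study
\[
 \cT^{(n)}_u:=\sigma\big(T_n(\lfloor n^2u\rfloor)\big),\qquad u\ge0.
\]
For $k\le n$, write $\ft|_k\in\bT_k$ for the result of $n-k$ down-moves. This is the shape spanned by the root and $k$ uniformly sampled leaves. Samples of different sizes are always taken to be nested.

\begin{definition}\label{def:B}
Let $x=(x_k,\,k\ge1)$, where $x_k$ is a distribution on $\bT_k$. For trees $\ft_n$ whose sizes tend to infinity, write $\ft_n\to x$ if the law of $\ft_n|_k$ converges to $x_k$ for every $k$. Let $\bB$ be the compact space of all such limits, with the product topology. For $x\in\bB$, let $(x|_k,\,k\ge1)$ be nested samples with laws $x_k$.

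Let $\bB_*$ be the set of $x\in\bB$ for which $\sigma(x|_k)$ converges in probability to a deterministic limit, which we denote by $\sigma(x)$. We give $\bB_*$ the topology of the graph $\{(x,\sigma(x))\}\subset\bB\times\bM$.
\end{definition}

Thus a point of $\bB_*$ is a system of sampled shapes whose branch points, when counted along paths, produce a compact weighted real tree $\sigma(x)$. The law of $\sigma(x|_k)$ is continuous in $x$, so $\bB_*$ and $\sigma$ are Borel and $\bB_*$ is a Lusin space. The sampled shapes of the down-up chain converge to a Feller diffusion $(\xi_u,\,u\ge0)$ on $\bB$; see Proposition \ref{prop:shapes}. We write $\bP_x$ for its law when started from $x$.

\begin{theorem}\label{thm:diffusion}
Let $x\in\bB$. Then $\bP_x$-a.s., $\xi_u\in\bB_*$ for all $u>0$, and $\cT_u:=\sigma(\xi_u)$ is $\dG$-continuous on $(0,\infty)$. It converges a.s.\ as $u\downarrow0$ if and only if $x\in\bB_*$, and the limit is then $\sigma(x)$. In particular, $\xi$ is a path-continuous strong Markov process on $\bB_*$.
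\end{theorem}

By convergence in $\bD((0,\infty),\bM)$ we mean convergence in the Skorokhod space $\bD([a,\infty),\bM)$ for all $a>0$. In the next theorem, $n$ may be restricted to a subsequence.

\begin{theorem}\label{thm:limit}
Start the down-up chains from arbitrary trees $\ft_n\in\bT_n$.
\begin{enumerate}[label=(\roman*),leftmargin=1cm]
\item $\cT^{(n)}$ converges in distribution in $\bD((0,\infty),\bM)$ if and only if $\ft_n\to x$ for some $x\in\bB$. The limit is then $(\cT_u,\,u>0)$ under $\bP_x$.
\item $\cT^{(n)}$ converges in distribution in $\bD([0,\infty),\bM)$ if and only if, in addition, there is $\cT_0\in\bM$ such that
\begin{equation}\label{eq:criterion}
 \sigma(\ft_n|_{k_n})\to\cT_0\quad\text{in probability, whenever }k_n\le n\text{ and }k_n\to\infty.
\end{equation}
In that case $x\in\bB_*$ and $\cT_0=\sigma(x)$.
\end{enumerate}
\end{theorem}

Convergence of $\sigma(\ft_n)$ cannot replace \eqref{eq:criterion}. Indeed, suppose that $\ft_n\to x\in\bB_*$ and $\sigma(\ft_n)\to\sigma(x)$, and give every leaf two children. This leaves $x$ unchanged but multiplies the limiting initial distances by $2^{-\gamma}$. By (i), the chain restores the distances of $\sigma(x)$ within $o(n^2)$ steps.

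\begin{theorem}\label{thm:stationary}
The process $\xi$ has a unique stationary distribution $\pi$, to which it converges in total variation from every initial state. The stationary down-up chains satisfy $\cT^{(n)}\to\cT$ in distribution in $\bD([0,\infty),\bM)$, with $\cT$ under $\bP_\pi$. There is a Borel map $\Psi$ such that $\xi_u=\Psi(\cT_u)$ $\bP_x$-a.s.\ for each $x\in\bB$ and $u>0$. Hence $\cT$ has the simple Markov property.
\end{theorem}

For $\alpha=\gamma=\frac12$, the stationary process $\cT$ is therefore the Aldous diffusion of \cite{FPRW23}, up to constant factors in time and distance: both are continuous, and both are finite-dimensional limits of the same chain. Theorem \ref{thm:diffusion} shows that it becomes strongly Markovian once sampled shapes are retained in the state. For general parameters, the stationary law of $\cT$ is the alpha-gamma CRT of \cite{CFW}. When $\gamma=1-\alpha$ this is a multiple of the stable tree of index $1/\alpha$ \cite{Marchal,CurienHaas}, so we obtain the stable Aldous diffusions proposed in \cite{ShiWinkel}.

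H\"older estimates of every order below $\frac14$ for one spine were given in \cite[Section 4.5]{FPRW18}. We find the exact range of exponents for the whole tree.

\begin{theorem}\label{thm:holder}
Let $x\in\bB$. Then $\bP_x$-a.s., for all $0<a<b$ and $\theta>0$, the path $(\cT_u,\,a\le u\le b)$ is $\theta$-H\"older for $\dG$ if and only if $\theta<\gamma/2$.
\end{theorem}

Finally, we treat the chain as Aldous first defined it.

\begin{theorem}\label{thm:unrooted}
Theorems \ref{thm:diffusion}--\ref{thm:holder} hold with $\gamma=\frac12$ for the Aldous chain on unrooted binary trees and the unrooted GHP metric.
\end{theorem}

In the unrooted case, $\xi$ is the process of sampled shapes of the diffusion of \cite{LMW}, up to a constant time factor, since both are limits of the same chain. So that diffusion carries a continuously evolving metric at all positive times, and at each fixed positive time the metric tree a.s.\ determines it.

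\subsection{Sampling and regrowth}

Running the chain for time $u$ has the same effect, in law, as keeping about $1/u$ sampled leaves and regrowing the tree by up-moves. So it suffices to show that neither operation moves a tree far in $\bM$. Growth from any tree with $k$ leaves and bounded rescaled height moves it by about $k^{-\gamma/2}$. Sampling can move a tree a long way, as the example above shows. We control it by a statistic $Z$, which is small when, along every ancestral line, about a proportion $\gamma$ of the branch points carry just a single leaf. Growth makes $Z$ small from any starting tree. This is why we need neither stationarity nor reversibility.

The algebraic part of the argument, in Section \ref{sec:prel}, follows known lines. Commutation relations for down-up chains were exploited by Fulman \cite{Fulman} and by F\'eray and Rivera-Lopez \cite{FRL}. Transition functions that are mixtures over a death process go back to Ethier and Griffiths \cite{EG}; see \cite{GRSZ} for the two-parameter Poisson--Dirichlet case. Limits such as Proposition \ref{prop:shapes} originate with Borodin and Olshanski \cite{BO}, and versions for trees are in \cite{LMW,NW,FRL}; see also \cite{Gambelin}. We include the short proofs in our setting. Convergence of the growth process itself is known \cite{CFW,CurienHaas}, and the principle that masses determine lengths is used in \cite{PitmWink09,FPRW18}. Our contribution begins in Section \ref{sec:metric} with metric estimates that are uniform over all trees. Section \ref{sec:limit} derives the scaling limits, and Section \ref{sec:stat} completes the proofs.

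\section{Down-up chains: preliminaries and representation as mixtures}\label{sec:prel}

\noindent Throughout, $p\ge2$ and $\delta\in(0,\gamma/2)$ are arbitrary, and $\|\cdot\|_p$ is the $L^p$ norm. Constants $C$ may depend on $\alpha,\gamma,p,\delta$. Unless stated otherwise, they do not depend on trees, sizes or times. We use Burkholder's inequality \cite[Theorem 2.11]{HallHeyde}, and its continuous-time version, in the following form. If a martingale $M$ starts from $0$ and has jumps bounded by $b$, then at any time
\begin{equation}\label{eq:burk}
 \|M\|_p\le C\big(\|\langle M\rangle^{1/2}\|_p+b\big).
\end{equation}

\subsection{The transition kernel}

Let $D_n$ and $U_n$ be the transition matrices of a down-move and an up-move from $\bT_n$. For $k\le n$, put $D_{n,k}=D_n\cdots D_{k+1}$ and $U_{k,n}=U_k\cdots U_{n-1}$. Set $\lambda_1=0$, $L_1=0$ and
\[
 \lambda_n=n(n-1-\alpha),\qquad L_n=\lambda_n(D_nU_{n-1}-I),\qquad n\ge2.
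\]
Let $X_n$ be the chain with generator $L_n$, that is, $T_n$ run by a Poisson clock of rate $\lambda_n$. Put $Y_n(u)=\sigma(X_n(u))$. The time of the $\lfloor n^2u\rfloor$th ring converges to $u$ in probability, locally uniformly. So $Y_n$ has a continuous limit if and only if $\cT^{(n)}$ has the same limit.

For $n\le\infty$, let $(N^n_u,\,u\ge0)$ be the death process that starts from $n$ and jumps from $k$ to $k-1$ at rate $\lambda_k$. It is always independent of everything else.

\begin{lemma}\label{lem:mixture}
For $k\le n$ we have $L_nD_{n,k}=D_{n,k}L_k$ and $U_{k,n}L_n=L_kU_{k,n}$. Moreover,
\begin{equation}\label{eq:mixture}
 e^{uL_n}=\sum_{k=1}^n\bP(N^n_u=k)\,D_{n,k}U_{k,n}.
\end{equation}
\end{lemma}

\begin{proof}
We claim that for $n\ge2$,
\begin{equation}\label{eq:commute}
 \lambda_{n+1}U_nD_{n+1}=\lambda_nD_nU_{n-1}+(2n-\alpha)I.
\end{equation}
The left side counts, with weights, the ways to insert a leaf into $\ft\in\bT_n$ and then delete a leaf. Deleting the new leaf contributes $(n-\alpha)I$. Now fix an old leaf $\ell$ with parent $v$, and compare deleting $\ell$ after the insertion with deleting it before.

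Suppose that $v$ has two children, $\ell$ and $v'$. Deleting $\ell$ replaces four sites, namely $v$ and its three incident edges, by a single edge with the weight of $vv'$. The lost weight is $(1-\alpha)+\gamma+(\alpha-\gamma)=1$. If $v$ has more children, the two sites $v$ and $v\ell$ are replaced by $v$, and the lost weight is $\alpha+(1-\alpha)=1$. Insertion at any of the sites just named gives back $\ft$, in either order of the operations. Every other site has the same weight and gives the same result in both orders. Summing over $\ell$ proves \eqref{eq:commute}.

Since $\lambda_{n+1}-\lambda_n=2n-\alpha$, we get $L_n=\lambda_{n+1}(U_nD_{n+1}-I)$, which also holds for $n=1$. Hence $L_{n+1}D_{n+1}=D_{n+1}L_n$ and $U_nL_{n+1}=L_nU_n$, and we can iterate. Finally, $Q_k=D_{n,k}U_{k,n}$ satisfies $L_nQ_k=D_{n,k}L_kU_{k,n}=\lambda_k(Q_{k-1}-Q_k)$. So both sides of \eqref{eq:mixture} solve $F'=L_nF$ with $F(0)=I$.
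\end{proof}

A \emph{growth process} with \emph{seed} $\fs\in\bT_k$ is the sequence $(G_m,\,m\ge k)$ obtained from $G_k=\fs$ by up-moves. The lemma says that if $X_n(0)=\ft$ and $j\le n$, then
\begin{equation}\label{eq:regrow}
 X_n(u)|_j\ \text{ has the law of $G_j$ grown from the seed $\ft|_N$, where $N=N^j_u$.}
\end{equation}
Let $\pi_n$ be the law of $G_n$ grown from the tree with one leaf. It charges every element of $\bT_n$. The lemma gives $\pi_nL_n=0$ and shows that $\pi_n$ is the unique stationary law. Also $\pi_{n+1}D_{n+1}=\pi_n(I+L_n/\lambda_{n+1})=\pi_n$.

\begin{lemma}\label{lem:death}
For $n\le\infty$ and $u>0$ we have $\|N^n_u\|_p\le C(1+1/u)$ and $\|1/N^n_u\|_p\le C(u+1/n)$. As $u+1/n\to0$, we have $(u+1/n)N^n_u\to1$ in probability.
\end{lemma}

\begin{proof}
The hitting time $\tau_j$ of $j\le n$ is a sum of independent exponential variables with rates $\lambda_i$, $j<i\le n$, and $i^2/C\le\lambda_i\le i^2$. So $\|\tau_j\|_{2p}\le C/j$ and $\bP(N^n_u>j)\le C(ju)^{-2p}$, which gives the first bound. Next let $j=\lfloor(8e(u+1/n))^{-1}\rfloor$. Keeping only the terms with $j<i\le2j$ gives $\bP(N^n_u\le j)\le(4j^2u)^j/j!\le2^{-j}$. Thus $\bE[(N^n_u)^{-p}]\le(j+1)^{-p}+2^{-j}$, which gives the second bound. The last claim follows from Chebyshev's inequality, since $\tau_j$ has mean $1/j-1/n+O(j^{-2})$ and variance $O(j^{-3})$.
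\end{proof}

\subsection{The diffusion of sampled shapes}

For $g\colon\bT_k\to\mathbb R$, let $\Phi_g(x)=\bE[g(x|_k)]$. Here $x$ is a point of $\bB$ or a finite tree, and we put $\Phi_g=0$ on trees with fewer than $k$ leaves. These functions make $\overline\bB=\bB\cup\bigcup_n\bT_n$ a compact metrizable space. Two independent samples of fixed sizes from a large tree are disjoint with probability tending to one. So independent samples of sizes $k$ and $k'$ from $x\in\bB$ can be obtained by splitting the leaves of $x|_{k+k'}$ uniformly. Hence the $\Phi_g$ form an algebra on $\bB$, which is dense in $C(\bB)$ by the Stone--Weierstrass theorem. Since $\pi_n(\Phi_g)=\pi_k(g)$ for $n\ge k$, the laws $\pi_n$ converge weakly to a law $\pi$ on $\bB$.

\begin{proposition}\label{prop:shapes}
There is a path-continuous Feller process $\xi$ on $\bB$ with semigroup $P_u\Phi_g=\Phi_{e^{uL_k}g}$. If $X_n(0)\to\xi_0$ in distribution, then $X_n\to\xi$ in distribution in $\bD([0,\infty),\overline\bB)$. In particular, $\pi$ is stationary for $\xi$.
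\end{proposition}

\begin{proof}
Let $g\colon\bT_k\to[0,1]$. On $\bT_n$ we have $|L_n\Phi_g|=|D_{n,k}L_kg|\le k^2$. One step changes $\Phi_g$ by at most $k/n$, since it only affects samples that contain the moved leaf. Steps occur at rate at most $n^2$. So $\Phi_g(X_n)$ is the sum of a $k^2$-Lipschitz process and a martingale with $k^2$-Lipschitz bracket and jumps at most $k/n$. It follows that $(X_n)$ is tight with continuous limit points. For later use we note that, by \eqref{eq:burk}, from any initial state
\begin{equation}\label{eq:poly}
 \|\Phi_g(X_n(r))-\Phi_g(X_n(0))\|_p\le Ck^2\big(r+\sqrt r+1/n\big).
\end{equation}
By Lemma \ref{lem:mixture}, the conditional mean of $\Phi_g(X_n(u+r))$ given the past at time $u$ is $\Phi_{e^{rL_k}g}(X_n(u))$. This passes to any limit point. Every $x\in\bB$ is the initial state of some limit point. By density, $P_u$ therefore extends to a Feller semigroup, and every limit point is Markov with this semigroup.
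\end{proof}

\section{Metric estimates for growth and sampling}\label{sec:metric}

\noindent We take $\dG$ to be the infimum, over isometric embeddings in a common space, of the maximum of the Hausdorff distance, the Prokhorov distance and the distance between the roots. The height $H$, the largest distance from the root, is then $2$-Lipschitz on $\bM$. For $\ft\in\bT_n$ we write $H(\ft)=H(\sigma(\ft))\le n^{1-\gamma}$.

Let $v\wedge w$ be the last common ancestor of two vertices. A function $f$ that vanishes at $\rho$ and is nondecreasing along ancestral lines defines a pseudometric $f(v)+f(w)-2f(v\wedge w)$. We compare trees by two operations.
\begin{enumerate}[label=(G\arabic*),leftmargin=1.3cm]
\item Replacing $f$ by $f'$, with the same measure, costs at most $4\max|f-f'|$ in $\dG$.
\item Passing to a subset that contains $\rho$, with a new measure, costs at most the larger of the Hausdorff and Prokhorov distances.
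\end{enumerate}
In particular, deleting a leaf from $\ft\in\bT_n$, or making one down-up step, moves $\sigma(\ft)$ by at most $Cn^{-\gamma}$.

Let $h(v)$ be the graph distance from $\rho$ to $v$. For $w\ne\rho$, the \emph{bush} $B_w$ is the set of leaves that descend from the parent of $w$ but not from $w$. The bushes along an ancestral line $(\rho,v]$ are disjoint, and all but the first are nonempty. Define
\[
 a(v)=\#\{w\in(\rho,v]\colon|B_w|=1\},\qquad z(v)=a(v)-\gamma h(v),\qquad Z(\ft)=n^{-\gamma}\max_v|z(v)|.
\]
Note that $z$ changes by at most one along an edge, so $Z\le H$.

When the sizes of all trees involved are comparable to $k$, we write $W\prec b$ if $\|W\|_p\le C_{p,\eps}k^\eps b$ for all $p\ge2$ and $\eps>0$. Such bounds can be multiplied. Since $p$ is arbitrary, they are preserved by taking a maximum of $k^{O(1)}$ variables and by conditioning on an event of probability $k^{-O(1)}$.

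\subsection{Transporting mass between leaves}

Let $\ft\in\bT_k$. At each branch point, fix a child with the fewest descendant leaves and call it \emph{light}. Following light children from $v\ne\rho$ leads to a leaf $\ell(v)$ in at most $\log_2k$ steps.

\begin{lemma}\label{lem:transport}
Let $\mu$ be the uniform distribution on the leaves of $\ft\in\bT_k$. Let $\nu$ be a random distribution on the leaves such that $|\nu(I)-\mu(I)|\prec\sqrt{|I|}/k$, uniformly over deterministic sets $I$. Then, in $\sigma(\ft)$, the Prokhorov distance between $\mu$ and $\nu$ and the Hausdorff distance between $\sigma(\ft)$ and the support of $\nu$ are both $\prec k^{-\gamma/2}$.
\end{lemma}

\begin{proof}
Join two leaves if their graph distance is at most $2\log_2k+1$. Applying $\ell(\cdot)$ along paths of $\ft$ shows that this graph is connected. By Sekanina's theorem \cite{Sekanina}, the vertices of a finite connected graph can be listed so that consecutive ones are at distance at most three. So we can list the leaves with consecutive distances in $\ft$ at most $b=6\log_2k+3$.

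Let $\Gamma\ge1$ be minimal such that $|\nu(I)-\mu(I)|\le\Gamma\sqrt{|I|}/k$ for all intervals $I$ of the list. Then $\Gamma\prec1$. An interval with $\nu(I)=0$ has length at most $\Gamma^2$. So every vertex is within graph distance $b(\Gamma^2+1)$ of the support of $\nu$.

Cut the list into at most $2k/r$ intervals of length at most $r=\lceil k^\gamma\rceil$. Within each interval, match the mass of $\mu$ with that of $\nu$ in order, starting from the left. Partial sums differ by at most $\Gamma\sqrt r/k$, and the atoms of $\mu$ have size $1/k$. So matched leaves are at most $\Gamma\sqrt r+1$ places apart, and mass at most $\Gamma\sqrt r/k$ per interval is unmatched. The Prokhorov distance is thus at most $\max\{k^{-\gamma}b(\Gamma\sqrt r+1),\,2\Gamma/\sqrt r\}\prec k^{-\gamma/2}$.
\end{proof}

\subsection{Growth from an arbitrary seed}

\begin{lemma}\label{lem:urn}
Let $0<c\le1$. Suppose that $(W_j,\,j\ge k)$ starts from a constant $W_k\in(0,k]$, and that $W_{j+1}-W_j$ is $1$ with conditional probability $cW_j/(j-\alpha)$ and $0$ otherwise. Then $\|W_m\|_p\le C(1+W_k)m/k$ for all $m\ge k$, and
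\[
 \|W_m-(m/k)^cW_k\|_p\le C\sqrt{1+W_k}\qquad\text{for }k\le m\le2k.
\]
\end{lemma}

\begin{proof}
For integer $p$, step $j$ multiplies the mean of $W(W+1)\cdots(W+p-1)$ by $1+pc/(j-\alpha)$. This gives the first bound. Let $b_j=\prod_{i=k}^{j-1}(1+c/(i-\alpha))=(j/k)^c(1+O(1/k))$. Up to time $m\le2k$, the martingale $W_j/b_j$ has bounded jumps and bracket at most $CW_m$. Now apply \eqref{eq:burk}.
\end{proof}

Consider a growth process with seed $\fs\in\bT_k$. Each edge of $\fs$, and each leaf edge that is later attached directly to a branch point of $\fs$, develops by insertions into a subtree of $G_m$. We call these subtrees \emph{offshoots}. They partition the edges of $G_m$. The edges and new branch points of an offshoot have total weight at most one initially, and each insertion into it adds one. Let $R$ be one plus the largest number of insertions into an offshoot. Then every offshoot has at most $R$ leaves of $G_m$ and diameter at most $R$. There are at most $2k$ offshoots at time $k$, and at most one starts at each later time. Lemma \ref{lem:urn} gives
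\begin{equation}\label{eq:offshoot}
 \bE[R^p]\le Ck(m/k)^p+C\sum_{i>k}(m/i)^p\le Ck(m/k)^p.
\end{equation}

\begin{lemma}\label{lem:double}
For $\fs\in\bT_k$ and $k\le m\le2k$,
\[
 \dG(\sigma(G_m),\sigma(\fs))\prec k^{-\gamma/2}(1+H(\fs)),\qquad
 \big(m^\gamma Z(G_m)-k^\gamma Z(\fs)\big)_+\prec k^{\gamma/2}(1+H(\fs)).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:offshoot}, $R\prec1$. Every vertex of $G_m$ is within graph distance $R$ of the root or of a branch point of $\fs$.

\emph{Step 1: heights.} Fix a branch point $v$ of $\fs$, and let $h_j,a_j,z_j$ be the values of $h(v),a(v),z(v)$ in $G_j$. An insertion on one of the $h_j$ edges below $v$ increases both $h_j$ and $a_j$ by one. This has probability $\gamma h_j/(j-\alpha)$. A bush with one leaf gains a second through an insertion on its leaf edge or at its branch point, which have total weight $(1-\alpha)+(\alpha-\gamma)$. So with probability $(1-\gamma)a_j/(j-\alpha)$, $a_j$ decreases by one and $h_j$ is unchanged. No other insertion changes $h_j$ or $a_j$.

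Apply Lemma \ref{lem:urn} with $c=\gamma$ and $h_k\le k^\gamma H(\fs)$. Each leaf of $\fs$ stays within distance $R$ of its parent in $\fs$, so
\begin{equation}\label{eq:heights}
 \max_{v\in\fs}\big|m^{-\gamma}h_{G_m}(v)-k^{-\gamma}h_{\fs}(v)\big|\prec k^{-\gamma/2}(1+H(\fs)).
\end{equation}

\emph{Step 2: the statistic $Z$.} The same transition probabilities give
\[
 z_{j+1}=\Big(1-\frac{1-\gamma}{j-\alpha}\Big)z_j+\eta_j,
\]
where the $\eta_j$ are bounded martingale differences with conditional variance at most $Ch_j/k$. The factor lies in $[0,1]$, as $k\ge2$ when there is a branch point. Hence $z_m=c'z_k+\sum_jc_j\eta_j$ with deterministic $c',c_j\in[0,1]$. By \eqref{eq:burk} and Lemma \ref{lem:urn}, the sum is $\prec\sqrt{h_k}$. Taking the maximum over $v$, and adding $R$ for the remaining vertices of $G_m$, proves the second claim.

\emph{Step 3: masses.} The \emph{cell} of a vertex $v\ne\rho$ of $\fs$ consists of $v$, the offshoot of the edge below $v$, and the offshoots attached at $v$ after time $k$. The weights of the cells form a P\'olya urn. The initial weight is $1-\alpha$ for a leaf and $(c-1)\alpha$ for a branch point with $c$ children. Using extra randomness, refine the colour of each branch point into $c-1$ colours of initial weight $\alpha$, one for each child $w$ that is not light. Merge the colour of this $w$ with that of the leaf $\ell(w)$. Every leaf of $\fs$ but one is of the form $\ell(w)$ for exactly one such $w$. We obtain a P\'olya urn indexed by the leaves of $\fs$, with initial weights $1,\ldots,1,1-\alpha$.

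Send each new leaf of $G_m$ to the leaf of $\fs$ whose colour it received, and leave the old leaves in place. Let $\nu$ be the image of the uniform distribution on the leaves of $G_m$. No leaf moves further than $R(2+\log_2k)$. Lemma \ref{lem:urn} with $c=1$ gives $|\nu(I)-|I|/k|\prec\sqrt{|I|}/k$, so Lemma \ref{lem:transport} applies in $\fs$. Graph distances between vertices of $\fs$ are stretched by a factor of at most $R$ in $G_m$. So, in $\sigma(G_m)$, the uniform distributions on the leaves of $G_m$ and of $\fs$ are at Prokhorov distance $\prec k^{-\gamma/2}$.

Now use (G2) to pass from $\sigma(G_m)$ to the vertices of $\fs$, and then (G1) with \eqref{eq:heights}.
\end{proof}

\begin{proposition}\label{prop:growth}
For every seed $\fs\in\bT_k$ and all $m\ge k$,
\begin{align}
 \|\dG(\sigma(G_m),\sigma(\fs))\|_p&\le Ck^{-\delta}(1+H(\fs)),\label{eq:up}\\
 \|H(G_m)\|_p&\le C(1+H(\fs)),\notag\\
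 \|Z(G_m)\|_p&\le C(k/m)^{\delta}(1+H(\fs)).\notag
\end{align}
Moreover, $\sigma(G_m)$ converges in probability to a limit $\cG_\infty$, which also satisfies \eqref{eq:up}.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:double} conditionally at the times $k_i=\min\{2^ik,m\}$, until $m$ is reached. As $H$ is Lipschitz, $\|1+H(G_{k_{i+1}})\|_p\le(1+Ck_i^{-\delta})\|1+H(G_{k_i})\|_p$. The product of these factors is bounded, which proves the second inequality. Summing the two estimates of the lemma then gives \eqref{eq:up} and
\[
 m^\gamma\|Z(G_m)\|_p\le k^\gamma H(\fs)+Cm^{\gamma-\delta}(1+H(\fs)),
\]
which implies the third inequality. Finally, \eqref{eq:up} with seed $G_j$ shows that $(\sigma(G_j))$ is Cauchy in probability.
\end{proof}

\subsection{Sampling from an arbitrary tree}

A large sample is always concentrated near a deterministic space. The distance from that space to the original tree is controlled by $Z$.

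\begin{proposition}\label{prop:sample}
For $\ft\in\bT_m$ and $k\le m\le3k$, there is a deterministic $\cC_k(\ft)\in\bM$ such that
\begin{align}
 \|\dG(\sigma(\ft|_k),\cC_k(\ft))\|_p&\le Ck^{-\delta}(1+H(\ft)),\label{eq:conc}\\
 \dG(\cC_k(\ft),\sigma(\ft))&\le Ck^{-\gamma}+C\sum_{j=k+1}^m\frac{\bE[Z(\ft|_j)]}{j}.\label{eq:bias}
\end{align}
\end{proposition}

\begin{proof}
Let $A_j$ be the leaf set of $\ft|_j$. For a vertex $v$ of $\ft$, let $h_j(v)$ be the number of bushes along $(\rho,v]$ that meet $A_j$, and let $a_j(v)$ be the number that meet it in exactly one leaf. If $v\ne\rho$ is a vertex of $\ft|_j$, then its values of $h$ and $a$ in $\ft|_j$ are $h_j(v)+1$ and $a_j(v)$. For general $v\ne\rho$, take the last vertex of $(\rho,v]$ that has descendants in $A_j$, and let $v'$ be the last common ancestor of those descendants. Then $v'$ is a vertex of $\ft|_j$, and each of $h_j$ and $a_j$ differs by at most one between $v$ and $v'$. Hence
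\begin{equation}\label{eq:defect}
 |a_j(v)-\gamma h_j(v)|\le j^\gamma Z(\ft|_j)+3.
\end{equation}

Let $\cC_k(\ft)$ be the vertex set of $\ft$, with the uniform distribution on all its leaves and the pseudometric given by $f(v)=k^{-\gamma}\bE[h_k(v)]$. Removing a uniform leaf from $A_j$ decreases $h_j(v)$ by one with probability $a_j(v)/j$. So
\[
 \bE[h_{j-1}(v)]=(1-\gamma/j)\,\bE[h_j(v)]-j^{-1}\bE[a_j(v)-\gamma h_j(v)].
\]
Iterate this from $h_m(v)=h(v)-1\le m$, using \eqref{eq:defect} and $\prod_{j=k+1}^m(1-\gamma/j)=(k/m)^\gamma(1+O(1/k))$. Together with (G1), this gives \eqref{eq:bias}.

For \eqref{eq:conc}, first let $A_k$ contain each leaf independently with probability $k/m$. Then $h_k(v)$ is a sum of $h(v)$ independent indicators, and $|A_k\cap I|$ is a sum of $|I|$ independent indicators. They differ from their means by $\prec\sqrt{h(v)}$ and $\prec\sqrt{|I|}$. The uniform sample is obtained by conditioning on $|A_k|=k$. This event has probability at least $1/(m+1)$, since $k$ is the mode. So for the uniform sample,
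\[
 \max_v\big|h_k(v)-\bE[h_k(v)]\big|\prec k^{\gamma/2}(1+H(\ft)),\qquad
 \Big|\frac{|A_k\cap I|}{k}-\frac{|I|}{m}\Big|\prec\frac{\sqrt{|I|}}{m}.
\]
By the first bound and (G1), we may replace the metric of $\sigma(\ft|_k)$ by the one induced from $\cC_k(\ft)$. Distances in $\cC_k(\ft)$ are at most three times those in $\sigma(\ft)$. So the second bound, Lemma \ref{lem:transport} and (G2) complete the proof.
\end{proof}

\section{Continuum tree evolutions as scaling limits}\label{sec:limit}

\subsection{Moment estimates}

\begin{proposition}\label{prop:moments}
Let $X_n(0)=\ft$ and $0<u\le1$, and put $\kappa=1+\min\{1/u,\ \sup_j\|H(\ft|_j)\|_p\}$. Then for $k\le m\le n$ and $r>0$,
\begin{align}
 \big\|\dG\big(\sigma(X_n(u)|_k),\sigma(X_n(u)|_m)\big)\big\|_p&\le C\kappa\,(ku)^{-\delta},\label{eq:scales}\\
 \big\|\dG\big(Y_n(u),Y_n(u+r)\big)\big\|_p&\le C\kappa\,u^{-\delta}(r+1/n)^{\delta}.\label{eq:incr}
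\end{align}
\end{proposition}

\begin{proof}
Let $N=N^j_u$ and $c\in\{0,\delta\}$. Then $\|(1+H(\ft|_N))N^c\|_p\le C\kappa u^{-c}$ by Lemma \ref{lem:death}: use $H(\ft|_N)\le N$ for the first term of the minimum, and condition on $N$ for the second. By \eqref{eq:regrow} and Proposition \ref{prop:growth}, for all $j\le n$,
\begin{equation}\label{eq:HZ}
 \|H(X_n(u)|_j)\|_p\le C\kappa,\qquad\|Z(X_n(u)|_j)\|_p\le C\kappa\,(ju)^{-\delta}.
\end{equation}
For $m\le2k$, apply Proposition \ref{prop:sample} conditionally on $X_n(u)|_m$ to obtain \eqref{eq:scales}. The general case follows by summing over dyadic scales.

By \eqref{eq:mixture}, given $X_n(u)$ we may realize $X_n(u+r)$ by growth from $X_n(u)|_{N'}$, where $N'$ is an independent copy of $N^n_r$. By \eqref{eq:scales}, \eqref{eq:up} and \eqref{eq:HZ}, both $Y_n(u)$ and $Y_n(u+r)$ are within $L^p$ distance $C\kappa u^{-\delta}\|(N')^{-\delta}\|_p$ of $\sigma(X_n(u)|_{N'})$. Lemma \ref{lem:death} gives \eqref{eq:incr}.
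\end{proof}

\begin{lemma}\label{lem:chain}
Let $p\ge4/\delta$ and $K\ge1$, and let $I$ be a compact interval of length $|I|\le1$. Suppose that $\|\dG(Y_n(u),Y_n(u'))\|_p\le K(|u-u'|+1/n)^\delta$ for $u,u'\in I$. Then
\[
 \Big\|\sup_{u,u'\in I}\dG(Y_n(u),Y_n(u'))\Big\|_p\le CK\big(|I|^\delta+n^{-\delta/2}\big).
\]
\end{lemma}

\begin{proof}
Bisect $I$ until, after $J$ rounds, the pieces have length at most $n^{-2}$. Then $2^J\le2n^2$. The number of steps in a final piece is Poisson with mean at most one, and each step has size at most $Cn^{-\gamma}$. Dyadic chaining bounds the left side by
\[
 CK\sum_{i=0}^J2^{i/p}\big((2^{-i}|I|)^\delta+n^{-\delta}\big)+C2^{J/p}n^{-\gamma}\le CK\big(|I|^\delta+n^{2/p-\delta}\big).\qedhere
\]
\end{proof}

\subsection{Convergence at positive times}

\begin{proposition}\label{prop:positive}
Suppose that $X_n(0)$, possibly random, converges in distribution to $\xi_0\in\bB$. Then a.s.\ $\xi_u\in\bB_*$ for all $u>0$, and $u\mapsto\sigma(\xi_u)$ is continuous on $(0,\infty)$. Moreover, $(X_n,Y_n)\to(\xi,\sigma(\xi))$ in distribution in $\bD((0,\infty),\overline\bB\times\bM)$.
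\end{proposition}

\begin{proof}
Fix $0<a<b$, and let constants depend on $a$ and $b$. For $u\in[a,b]$, the bounds \eqref{eq:scales} and \eqref{eq:incr} hold with right sides $Ck^{-\delta}$ and $C(r+1/n)^\delta$, uniformly in the initial state. For $u>1$ this uses the Markov property at time $u-1$.

By \eqref{eq:scales}, $Y_n(u)$ is within $L^p$ distance $Ck^{-\delta}$ of the finite set $\sigma(\bT_k)$. As $\bM$ is complete, $(Y_n(u))_n$ is tight. By Lemma \ref{lem:chain}, the probability that $Y_n$ oscillates by more than $\eps$ on some subinterval of $[a,b]$ of length $r$ has upper limit at most $C\eps^{-p}r^{\delta p-1}$. So $(X_n,Y_n)$ is tight, with continuous limit points. Let $(\xi,Y)$ be one of them. By Proposition \ref{prop:shapes}, it remains to show that a.s.\ $\xi_u\in\bB_*$ and $Y(u)=\sigma(\xi_u)$ for all $u\in[a,b]$ simultaneously.

Consider the continuous process
\[
 F_k(u)=\sum_{\fs\in\bT_k}(\xi_u)_k(\fs)\,\min\{1,\dG(\sigma(\fs),Y(u))\},
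\]
and define $F^n_k$ in the same way from $(X_n,Y_n)$. By \eqref{eq:scales} and Jensen's inequality, $\|F^n_k(u)\|_p\le Ck^{-\delta}$. With $g=\min\{1,\dG(\sigma(\cdot),Y_n(u))\}$ on $\bT_k$, we have
\[
 |F^n_k(u+r)-F^n_k(u)|\le|\Phi_g(X_n(u+r))-\Phi_g(X_n(u))|+\dG(Y_n(u),Y_n(u+r)).
\]
The function $g$ is known at time $u$, so \eqref{eq:poly} applies conditionally. Letting $n\to\infty$, we obtain $\|F_k(u)\|_p\le Ck^{-\delta}$ and
\[
 \|F_k(u+r)-F_k(u)\|_p\le C\min\{k^{-\delta},k^2r^\delta\}\le Ck^{-\delta/2}r^{\delta^2/6}.
\]
For $p>6/\delta^2$, Kolmogorov's criterion gives $\|\sup_{[a,b]}F_k\|_p\le Ck^{-\delta/2}$. The $p$th powers are summable in $k$, so $\sup_{[a,b]}F_k\to0$ a.s. By Definition \ref{def:B}, this is the required statement.
\end{proof}

We can now allow $n=\infty$. Put $\bT_\infty=\bB$, $X_\infty=\xi$ and $Y_\infty(u)=\cT_u=\sigma(\xi_u)$ for $u>0$. By Proposition \ref{prop:shapes}, \eqref{eq:regrow} holds for $n=\infty$ and finite $j$. If $\ft_n\to x$, then the seed $\ft_n|_{N^n_u}$ converges in distribution on the countable set $\bigcup_k\bT_k$. So Propositions \ref{prop:growth} and \ref{prop:positive} show that, under $\bP_x$,
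\begin{equation}\label{eq:regrowinf}
 \cT_u\ \text{ has the law of $\cG_\infty$ grown from the seed $x|_N$, where $N=N^\infty_u$.}
\end{equation}
The proof of Proposition \ref{prop:moments} thus applies to $n=\infty$. Fatou's lemma extends \eqref{eq:scales} to $m=\infty$, where $\xi_u|_\infty=\xi_u$. Lemma \ref{lem:chain} for $n=\infty$ is Kolmogorov's criterion.

\subsection{Behaviour at time zero}

\begin{proposition}\label{prop:zero}
Let $n_i\le\infty$ tend to infinity, let $\ft_i\in\bT_{n_i}$, and let $\cT_0\in\bM$. Write $Y^i$ for the process $Y_{n_i}$ with $X_{n_i}(0)=\ft_i$. The following are equivalent.
\begin{enumerate}[label=(\alph*),leftmargin=1cm]
\item $\sigma(\ft_i|_{k_i})\to\cT_0$ in probability for all finite $k_i\le n_i$ with $k_i\to\infty$.
\item For every $\eps>0$, $\ \lim_{r\downarrow0}\limsup_i\bP\big(\sup_{0<u\le r}\dG(Y^i(u),\cT_0)>\eps\big)=0$.
\end{enumerate}
\end{proposition}

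\begin{proof}
We drop the index $i$. Assume (a), and fix $\eps>0$ and $p>8/\delta$. Constants may now depend on $\eps$ and on the sequence. By (a), there is $j_0$ such that for all large $i$,
\[
 \bP\big(\dG(\sigma(\ft|_j),\cT_0)\le\eps\big)\ge\tfrac12\qquad\text{for all finite $j$ with }j_0\le j\le n.
\]

We first improve this to a moment bound. Let $j'=\min\{2j,n\}$. Two independent copies $\fs,\fs'$ of $\ft|_j$ can be realized so that each is a uniform sample from the same $\ft|_{j'}$. For finite $n$, enlarge the union of the two leaf sets uniformly to size $j'$. For $n=\infty$, split $\ft|_{2j}$ in two. By \eqref{eq:conc}, both $\sigma(\fs)$ and $\sigma(\fs')$ are close to $\cC_j(\ft|_{j'})$. Writing $M_j=\|H(\ft|_j)\|_p$ and using independence, we get for $j\ge j_0$
\begin{equation}\label{eq:boot}
 \big\|(\dG(\sigma(\ft|_j),\cT_0)-\eps)_+\big\|_p\le2\|\dG(\sigma(\fs),\sigma(\fs'))\|_p\le Cj^{-\delta}(1+M_{j'}).
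\end{equation}
Since $H$ is Lipschitz, $M_j\le C+M_{j'}/4$ for all $j$ beyond some constant. As $M_j\le j$, iteration gives $\sup_jM_j\le C$. So the left side of \eqref{eq:boot} is at most $Cj^{-\delta}$ for all $j$, and $\kappa\le C$ in Proposition \ref{prop:moments}. By \eqref{eq:regrow} or \eqref{eq:regrowinf}, together with \eqref{eq:up} and Lemma \ref{lem:death},
\begin{equation}\label{eq:fixed}
 \big\|(\dG(Y(u),\cT_0)-\eps)_+\big\|_p\le C(u+1/n)^\delta.
\end{equation}

Let $I_q=[1/(q+1),1/q]$ for integers $1\le q\le n^{1/4}$. By \eqref{eq:incr} and Lemma \ref{lem:chain}, the oscillation of $Y$ on $I_q$ has $L^p$ norm at most $Cq^\delta(q^{-2\delta}+n^{-\delta/2})\le Cq^{-\delta}$. With \eqref{eq:fixed}, this gives
\[
 \bP\Big(\sup_{u\in I_q}\dG(Y(u),\cT_0)>2\eps\Big)\le Cq^{-\delta p},
\]
which is summable in $q$. For finite $n$, it remains to treat $[0,n^{-1/4}]$. Cut it into at most $n^2$ intervals of length at most $n^{-2}$. On each, use \eqref{eq:fixed} at the right endpoint and the bound $Cn^{-\gamma}$ on the $L^p$ norm of the oscillation. The probability that $\dG(Y(u),\cT_0)$ exceeds $2\eps$ on $[0,n^{-1/4}]$ is then at most $Cn^{2-\delta p/4}$, which tends to zero. This proves (b).

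Now assume (b), and let $k\le n$ be finite with $k\to\infty$. Put $u=1/k-1/n+1/k^2$ and $N=N^n_u$. In probability, $Y(u)\to\cT_0$ by (b), and $N/k\to1$ by Lemma \ref{lem:death}. Realize $Y(u)$ by growth from $\ft|_N$, and let $\Delta=\dG(Y(u),\sigma(\ft|_N))$. By \eqref{eq:up}, $\Delta/(1+H(\ft|_N))\to0$ in probability. Since $H(\ft|_N)\le H(Y(u))+2\Delta$ and $H(Y(u))$ is tight, it follows that $\Delta\to0$. Thus $\sigma(\ft|_N)\to\cT_0$ in probability.

As $N$ is independent of the samples, there are deterministic $j\le n$ with $j/k\to1$ and $\sigma(\ft|_j)\to\cT_0$ in probability. Let $m=\max\{j,k\}$ and $\Delta'=\dG(\sigma(\ft|_j),\sigma(\ft|_k))$. Apply Proposition \ref{prop:sample} to $\ft|_m$. The sum in \eqref{eq:bias} has $o(m)$ terms, in each of which $Z\le3H(\ft|_m)$. So $\Delta'/(1+H(\ft|_m))\to0$ in probability. Since $H(\ft|_m)\le H(\ft|_j)+2\Delta'$, we get $\Delta'\to0$ as before. This proves (a).
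\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diffusion}]
The first claim is contained in Proposition \ref{prop:positive}. An a.s.\ limit of $\cT_u$ as $u\downarrow0$ is deterministic, by Blumenthal's zero-one law for $\xi$. Apply Proposition \ref{prop:zero} with $n_i=\infty$ and $\ft_i=x$ for all $i$. Then (a) says that $x\in\bB_*$ with $\sigma(x)=\cT_0$, and (b) says that $\cT_u\to\cT_0$ a.s. So paths started in $\bB_*$ are continuous in the topology of $\bB_*$. This topology has the same Borel sets as the one inherited from $\bB$, so the strong Markov property is that of the Feller process $\xi$.
\end{proof}

\section{Stationarity and path regularity}\label{sec:stat}

\subsection{Recovering shapes from distances}

\begin{lemma}\label{lem:ac}
For all $x\in\bB$ and $u>0$, the law $P_u(x,\cdot)$ is absolutely continuous with respect to $\pi$. Its total variation distance from $\pi$ is at most $\bP(N^\infty_u>1)$.
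\end{lemma}

\begin{proof}
For $\fs\in\bT_j$ we have $\pi_j(\fs)U_{j,n}(\fs,\cdot)\le\pi_n$. Let $C_k$ be the maximum of $1/\pi_j(\fs)$ over $j\le k$ and $\fs\in\bT_j$. Apply \eqref{eq:mixture} along a sequence $\ft_n\to x$ and pass to the limit. This gives $P_uF(x)\le C_k\pi(F)+\bP(N^\infty_u>k)$ for continuous $F$ with values in $[0,1]$, and hence for Borel ones. For the first claim, let $F$ be the indicator of a $\pi$-null set and let $k\to\infty$. For the second, note that $C_1=1$.
\end{proof}

For a space $\cT=(T,d,\rho,\mu)\in\bM$, write $(y\cdot y')=\frac12(d(\rho,y)+d(\rho,y')-d(y,y'))$. In a tree this is the height of $y\wedge y'$. Let
\[
 \oH(\cT)=\int d(\rho,y)\,\mu(dy),\qquad V(\cT)=\iint(y\cdot y')\,\mu(dy)\mu(dy').
\]
Thus $V$ is the mean length of the spine of a sampled 2-tree. Between $\cT$ and $\cT'$, each of these functionals changes by at most $C(1+H(\cT)+H(\cT'))\dG(\cT,\cT')$.

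\begin{lemma}\label{lem:recover}
There is a Borel map $\Psi$ on $\bM$ such that $\Psi(\sigma(x))=x$ for $\pi$-a.e.\ $x$. Moreover, $V(\sigma(x))>0$ for $\pi$-a.e.\ $x$.
\end{lemma}

\begin{proof}
Let $(G_n)$ be grown from the tree with one leaf, so that $G_n\sim\pi_n$. Let $\ell_1,\ldots,\ell_k$ be independent uniform leaves of $G_n$. Let $\eta_n$ be the least distance in $\sigma(G_n)$ between distinct vertices among $\rho$ and the $\ell_a\wedge\ell_b$, $a\ne b$. We claim that
\begin{equation}\label{eq:gap}
 \lim_{\eps\downarrow0}\limsup_n\bP(\eta_n<\eps)=0.
\end{equation}

View $G_j$ as a seed. If $\ell_1\wedge\ell_2$ is not a branch point of $G_j$, then one of the two leaves lies in an offshoot used by the ancestral line of the other. An ancestral line uses at most $j^\gamma H(G_j)$ offshoots. By \eqref{eq:offshoot} and Proposition \ref{prop:growth}, this event has probability at most $2j^\gamma\bE[H(G_j)R]/n\le Cj^{\gamma-1+1/p}$. For large $p$ this tends to zero as $j\to\infty$, uniformly in $n\ge j$.

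Now fix $j$ and an edge of $G_j$ that does not end in a leaf. Its length $W_n$ in $G_n$ increases with probability $\gamma W_n/(n-\alpha)$, so it a.s.\ reaches $2$. From then on, step $n$ multiplies the conditional mean of $1/(W_n-1)$ by $1-\gamma/(n-\alpha)$. Convergence of nonnegative martingales gives $\liminf n^{-\gamma}W_n>0$ a.s. This proves \eqref{eq:gap}.

The shape spanned by distinct leaves is determined by the set of triples of distinct indices with $(\ell_a\cdot\ell_b)>(\ell_a\cdot\ell_c)$. Let $\Psi_k(\cT)$ be the law of the shape read in this way from $k$ independent samples from $\cT$, with a fixed default shape if the triples fit no tree. By Proposition \ref{prop:positive} in stationarity, $(G_n,\sigma(G_n))\to(\xi_0,\sigma(\xi_0))$ in distribution, where $\xi_0\sim\pi$. The matrix $((\ell_a\cdot\ell_b))$ converges jointly to the corresponding matrix sampled from $\sigma(\xi_0)$. Each difference $(\ell_a\cdot\ell_b)-(\ell_a\cdot\ell_c)$ is zero or at least $\eta_n$ in absolute value. So by \eqref{eq:gap} the set of triples converges jointly as well. Hence, for continuous $F$ and $\fs\in\bT_k$,
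\[
 \bE\big[F(\xi_0)\,(\xi_0)_k(\fs)\big]=\bE\big[F(\xi_0)\,\Psi_k(\sigma(\xi_0))(\fs)\big].
\]
Thus $\Psi=(\Psi_k,\,k\ge1)$ is as required. Also by \eqref{eq:gap}, the limit of $(\ell_1\cdot\ell_2)$ is a.s.\ positive, so $V(\sigma(\xi_0))>0$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
Lemma \ref{lem:ac} gives convergence to $\pi$ in total variation, and hence uniqueness. The stationary chains converge on $[1,\infty)$ by Proposition \ref{prop:positive}, and so on $[0,\infty)$ by shifting time. Lemmas \ref{lem:ac} and \ref{lem:recover} give $\xi_u=\Psi(\cT_u)$ a.s. So $\cT$ inherits the simple Markov property from $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Sufficiency in (i) is Proposition \ref{prop:positive}. Suppose that $\cT^{(n)}$ converges in either of the two spaces, and let $x$ and $x'$ be limit points of $(\ft_n)$ in the compact space $\overline\bB$. Then $\cT_u$ has the same law under $\bP_x$ and $\bP_{x'}$ for all $u>0$. The same is true of $\xi_u=\Psi(\cT_u)$, and letting $u\downarrow0$ gives $x=x'$. So $(\ft_n)$ converges.

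If the convergence holds in $\bD([0,\infty),\bM)$, then $\sigma(\ft_n)$ has a limit $\cT_0$, and tightness gives condition (b) of Proposition \ref{prop:zero} for $\cT^{(n)}$. This condition is unaffected by passing to the Poisson clock, so \eqref{eq:criterion} follows. Conversely, \eqref{eq:criterion} gives (b). Together with (i), this yields convergence on $[0,\infty)$ to a limit that is continuous at zero with value $\cT_0$. Theorem \ref{thm:diffusion} then shows that $x\in\bB_*$ and $\sigma(x)=\cT_0$.
\end{proof}

\subsection{The H\"older exponent}

The estimate \eqref{eq:up} cannot hold with an exponent above $\gamma/2$, because the mean height fluctuates on that scale.

\begin{lemma}\label{lem:clt}
Let $\fs_k\in\bT_k$ satisfy $\sigma(\fs_k)\to\cT_0$, as $k\to\infty$ along some sequence, and let $\cG_\infty$ be grown from $\fs_k$. Then $k^{\gamma/2}(\oH(\cG_\infty)-\oH(\sigma(\fs_k)))$ converges in distribution to a centred normal variable with variance $V(\cT_0)$.
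\end{lemma}

\begin{proof}
Let $n_v$ be the number of leaves descending from $v\ne\rho$ in $G_j$, and put $S=\sum_vn_v$. Then
\[
 \oH(\sigma(G_j))=j^{-1-\gamma}S,\qquad V(\sigma(G_j))=j^{-2-\gamma}\sum_vn_v^2,\qquad S\le j^{1+\gamma}H(G_j)\le j^2.
\]
An insertion at the vertex $v$ increases $S$ by $h(v)+1$. An insertion on the edge below $v$ increases it by $n_v+h(v)+1$. Let $w_v$ be the combined weight of these two sites. The sum of $w$ over the descendants of $v$, including $v$, is $n_v-\alpha$. So $\sum_vw_vh(v)=S+O(j)$. The increment $\Delta S$ therefore satisfies
\[
 \bE[\Delta S\,|\,G_j]=\frac{(1+\gamma)S}{j-\alpha}+O(1),\qquad
 {\rm Var}(\Delta S\,|\,G_j)=\frac{\gamma}{j-\alpha}\sum_vn_v^2+O\big(j^{2\gamma}H(G_j)^2\big).
\]
It follows that the increment of $\oH(\sigma(G_j))$ is $O(j^{-\gamma})$, has conditional mean $O(j^{-1-\gamma})$, and has conditional variance
\[
 \gamma j^{-1-\gamma}V(\sigma(G_j))+O\big(j^{-2}(1+H(G_j))^2\big).
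\]
Multiply the increments by $k^{\gamma/2}$ and sum over $j\ge k$. The individual terms and the total drift are $O(k^{-\gamma/2})$. By Proposition \ref{prop:growth}, and since $\gamma<1$, the sum of the conditional variances tends to $V(\cT_0)$ in $L^1$. The terms with $j>k^2$ are negligible in $L^2$. The martingale central limit theorem \cite[Section 3.2]{HallHeyde} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
H\"older continuity for $\theta<\gamma/2$ follows from \eqref{eq:incr} with $n=\infty$ and Kolmogorov's criterion. For the converse, fix $u>0$ and $K<\infty$. Since $\oH$ is Lipschitz on sets of bounded height, it suffices to show that $\oH(\cT_\cdot)$ is a.s.\ not $\gamma/2$-H\"older with constant $K$ on any interval $[u,u+\eps]$. Let
\[
 E_i=\big\{|\oH(\cT_{u+(i+1)r})-\oH(\cT_{u+ir})|\le Kr^{\gamma/2}\big\},\qquad i\ge0.
\]
Let $q$ be the mass given to $[-K,K]$ by the centred normal law with variance $V(\cT_u)$. This is a function of $\xi_u$, and $q<1$ a.s.\ by Lemmas \ref{lem:ac} and \ref{lem:recover}.

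By \eqref{eq:regrowinf}, given the past at time $u+ir$, the tree $\cT_{u+(i+1)r}$ can be grown from the seed $\fs=\xi_{u+ir}|_N$, where $N=N^\infty_r$. Let $r\downarrow0$ with $i$ fixed. In probability, $rN\to1$ by Lemma \ref{lem:death}, and $\sigma(\fs)\to\cT_u$ by \eqref{eq:scales} and path continuity. A centred normal law gives no interval of length $2K$ more mass than $[-K,K]$. So by Lemma \ref{lem:clt}, applied along a.s.\ convergent subsequences, the conditional probability of $E_i$ given the past is at most $q$ plus an error that tends to zero in $L^1$. Conditioning successively gives
\[
 \limsup_{r\downarrow0}\bP(E_0\cap\cdots\cap E_{m-1})\le\bE[q^m].
\]
The right side tends to zero as $m\to\infty$.
\end{proof}

\subsection{The unrooted chain}

Forgetting the root does not turn the rooted chain into the unrooted one, because the root is never removed. However, the estimates transfer.

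\begin{proof}[Proof of Theorem \ref{thm:unrooted}]
Now $\bT_n$, $n\ge3$, is the set of unrooted binary trees. Every edge has weight $\frac12$, and the total weight is $n-\frac32$. Deleting a leaf replaces three edges by one, so the proof of \eqref{eq:commute} applies with $\lambda_n=n(n-\frac52)$ and with $2n-\frac32$ in place of $2n-\alpha$. We set $\lambda_3=0$, and Section \ref{sec:prel} then holds with the death process absorbed at $3$.

For a leaf $\ell$ of $\ft\in\bT_n$, let $\ft^\ell$ be $\ft$ rooted at $\ell$, a rooted tree with $n-1$ leaves. As unrooted spaces, $\sigma(\ft)$ and $\sigma(\ft^\ell)$ are within $Cn^{-1/2}$. Let $H$ be the diameter, which is again $2$-Lipschitz, and let $Z(\ft)=\max_\ell Z(\ft^\ell)\le CH(\ft)$. Any path of $\ft$ consists of at most two ancestral segments of $\ft^\ell$, with the same bushes except at their junction. So $Z(\ft)\le4Z(\ft^\ell)+Cn^{-1/2}$ for every $\ell$.

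Rooting a growth process at a leaf of its seed gives the rooted growth process with $\alpha=\gamma=\frac12$. Hence Proposition \ref{prop:growth} holds. A uniform set of $j$ leaves can be turned into a uniform set containing a given leaf $\ell$ by exchanging at most one leaf. This changes $\sigma$ and $Z$ of the sample by $O(j^{-1/2})$. Hence Proposition \ref{prop:sample} holds with $\cC_k(\ft)=\cC_{k-1}(\ft^\ell)$ for $k\le m\le2k$, which is the only range we used. Section \ref{sec:limit} and Lemma \ref{lem:ac} rely only on these results.

In Lemma \ref{lem:recover}, read the shape from the strict inequalities $d_{ab}+d_{ce}<d_{ac}+d_{be}$ between distances of sampled leaves. The branch points of the sample are among those of the rooted sample, so \eqref{eq:gap} still applies.

In Lemma \ref{lem:clt}, let $\oH$ be half the mean distance between two samples. Let $V$ be half the mean of $\frac12(d_{13}+d_{24}-d_{12}-d_{34})_+$, which is the distance between the geodesics joining two independent pairs of samples. It is positive $\pi$-a.s.\ by \eqref{eq:gap}. If the edge $e$ splits the leaves of $G_j$ into $n_e$ and $j-n_e$, then
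\[
 \oH=j^{-5/2}S,\quad\text{where }S=\sum_en_e(j-n_e),\qquad\text{and}\qquad V=j^{-9/2}\sum_en_e^2(j-n_e)^2.
\]
An insertion on $e$ increases $S$ by $n_e(j-n_e)$, plus the sum of the distances from $e$ to the leaves, plus $O(j)$. So $\Delta S$ has conditional mean $5S/(2j-3)+O(j)$ and conditional variance $j^{9/2}V/(2j-3)+O(j^3H^2)$. The increments of $\oH$ thus satisfy the same three estimates as in the proof of Lemma \ref{lem:clt}, with $\gamma=\frac12$. The proofs of Theorems \ref{thm:diffusion}--\ref{thm:holder} now apply without change.
\end{proof}

\end{document}
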